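\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{observation}[lemma]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\fopt}{\mathsf{fopt}}
\newcommand{\wcvd}{\textsc{WCVD}\xspace}
\newcommand{\wdh}{\textsc{WDHVD}\xspace}
\newcommand{\head}[1]{\bigskip\noindent{\bf #1}}
\newcommand{\problembox}[3]{\par\medskip\noindent\fbox{\begin{minipage}{.96\textwidth}
\textsc{#1}\\ {\bf Input:} #2\\ {\bf Question:} #3\end{minipage}}\par\medskip}

\title{Constant-Factor Approximation Algorithms for\\ Weighted Chordal and Distance Hereditary Vertex Deletion}
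\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a graph class $\F$, the \textsc{Weighted $\F$ Vertex Deletion} problem asks for a cheapest set of vertices whose removal places a given vertex-weighted graph in $\F$. Agrawal, Lokshtanov, Misra, Saurabh and Zehavi approximated this problem within $\OO(\log^2 n)$ for chordal graphs and within $\OO(\log^3 n)$ for distance hereditary graphs. Whether constant ratios are possible has remained open. We show that they are, by deterministic polynomial-time algorithms.
\begin{itemize}
\item \textsc{Weighted Chordal Vertex Deletion} can be approximated within a factor of $54$.
\item \textsc{Weighted Distance Hereditary Vertex Deletion}, that is, deletion to rankwidth at most one, can be approximated within a factor of $125$.
\end{itemize}
Both algorithms round a linear program that describes a fractional elimination ordering. The rounding does not destroy all obstructions, but it restricts the way in which the surviving ones interact, and a local ratio argument then finishes the job. As a by-product, the ratio for deletion to ptolemaic graphs drops from $68$ to $54$.
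\end{abstract}

\section{Introduction}

Every graph class $\F$ that is closed under induced subgraphs gives rise to the following covering problem.

\problembox{Weighted $\F$ Vertex Deletion}{A graph $G$ on $n$ vertices and weights $w:V(G)\to\mathbb{Q}_{\ge0}$.}{Among the sets $S\subseteq V(G)$ with $G-S\in\F$, find one of least total weight.}

\noindent
For every non-trivial such class the problem is {\sf NP}-hard~\cite{LewisY}, and it has no polynomial-time approximation scheme unless $\mathsf{P}=\mathsf{NP}$~\cite{LundY}. A constant ratio is thus the best one can aim for. Such a ratio is easy to obtain when $\F$ has finitely many minimal forbidden induced subgraphs. Beyond this case it is known for rather few classes, among them forests~\cite{BBF}, ptolemaic graphs~\cite{AKL} and graphs of bounded treewidth~\cite{Wlodarczyk}.

Agrawal et al.~\cite{ALMSZ} used balanced separators to obtain polylogarithmic ratios in three cases: minor-closed classes that exclude a planar graph, chordal graphs, and distance hereditary graphs. W{\l}odarczyk~\cite{Wlodarczyk} has since given a randomized constant-factor approximation in the first case. This paper settles the other two.
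\begin{enumerate}
\item For \textsc{Weighted Chordal Vertex Deletion} (\wcvd) we improve the ratio from $\OO(\log^2n)$ to $54$. This answers a question of~\cite{ALMSZ}.
\item For \textsc{Weighted Distance Hereditary Vertex Deletion} (\wdh) we improve the ratio from $\OO(\log^3n)$ to $125$. The existence of a constant ratio was stated as open in~\cite{AKL}.
\end{enumerate}

\paragraph{Our Methods.}
We use neither balanced separators nor multicuts. A chordal graph has a perfect elimination ordering, and we relax this ordering to numbers $x(u,v)$, read as the probability that $u$ precedes $v$. Further numbers $z(v)$ say to what extent $v$ is deleted. Follow a walk in which every three consecutive vertices induce a path. When the walk passes a vertex $v$, the $x$-value of its current edge grows by at most $z(v)$. Hence a walk on which the value climbs by a constant carries a constant amount of $z$. The algorithm has three steps.
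\begin{enumerate}
\item Solve the relaxation and delete the vertices with large $z$-value. This removes all small obstructions.
\item Cut every walk on which the value climbs past a threshold $\theta$ not far from $1/2$. In a chordal graph a vertex may be crossed in many different ways, and we cannot pay for each of them. However, at most two mutually exclusive events can have probability above $1/3$. It follows that a vertex $v$ is crossed in only two directions by walks of value near $\theta$, and that the thresholds for which $v$ has to be cut form a set of measure $\OO(z(v))$.
\item Show that the remaining graph always has an obstruction that meets every minimal solution in at most four vertices, and apply the local ratio method.
\end{enumerate}
For distance hereditary graphs the same plan works with paths on four vertices in place of paths on three.

Several ingredients come from earlier work. Chekuri and Madan~\cite{CM} introduced a relaxation for subset feedback set problems that fractionally orients the surviving graph. Ahn, Kim and Lee~\cite{AKL} adapted it to the inter-clique digraph of a graph with no induced $C_4$ or gem, and rounded it with a random threshold slightly above $1/2$. Their algorithm is the closest precursor of ours. We work in the input graph itself, with local distributions in the style of Sherali and Adams~\cite{SA}. Locally induced walks were used to detect holes by Nikolopoulos and Palios~\cite{NP}. The use of minimal solutions in a local ratio algorithm follows Bafna, Berman and Fujito~\cite{BBF}. Finally, Cao and Marx~\cite{CaoMarx} showed, for the reduced instances of \textsc{Interval Deletion}, that mutual domination of holes forces minimal hole covers to be local. Lemma~\ref{lem:reroute} is a statement of the same kind, guided by the structure of normal Helly circular-arc graphs~\cite{CGS}.

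\paragraph{Weighted Chordal Vertex Deletion.}
Here the task is to intersect all induced cycles of length at least four. For the unweighted problem, ratios that depend on the optimum were obtained by Jansen and Pilipczuk~\cite{JP}, by Agrawal et al.~\cite{ALMSZkernel}, and by Kim and Kwon~\cite{KKholes}, the last of these being $\OO(\opt\log\opt)$. As far as we know, the ratio $\OO(\log^2n)$ of~\cite{ALMSZ} has not been improved, even for unit weights. Ahn et al.~\cite{AKL} point out that $\OO(\log n)$ was already unknown.

\begin{theorem}\label{thm:chordal}
There is a deterministic polynomial-time $54$-approximation algorithm for \wcvd.
\end{theorem}

As a step towards this question, Ahn et al.~\cite{AKL} gave a $68$-approximation for deletion to ptolemaic graphs, which are the chordal graphs with no induced gem~\cite{HoworkaP}. Our algorithm covers this class at no extra cost.

\begin{corollary}\label{cor:pto}
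There is a deterministic polynomial-time $54$-approximation algorithm for weighted vertex deletion to ptolemaic graphs.
\end{corollary}

\paragraph{Weighted Distance Hereditary Vertex Deletion.}
A graph is distance hereditary if all its induced paths are shortest paths~\cite{HoworkaDH}. These are exactly the graphs of rankwidth at most one~\cite{Oum}. Kim and Kwon~\cite{KKdh} gave an approximation for the unweighted problem whose ratio depends on the optimum. The best ratio in terms of $n$ that we are aware of is the $\OO(\log^3n)$ of~\cite{ALMSZ}.

\begin{theorem}\label{thm:dh}
There is a deterministic polynomial-time $125$-approximation algorithm for \wdh.
\end{theorem}

We have not tried to optimize the running times, which are polynomials of large degree.

\section{Preliminaries}

\noindent{\bf Graphs.}
Graphs are finite, simple and undirected. We write $u\sim v$ if $u$ and $v$ are adjacent. The open and closed neighborhoods of $v$ are $N(v)$ and $N[v]$. For a vertex set $A$, the set $N(A)$ consists of the vertices outside $A$ that have a neighbor in $A$, and $f(A)=\sum_{v\in A}f(v)$ for any function $f$ on the vertices. We identify an induced subgraph with its vertex set when convenient. The length of a walk is its number of edges. A vertex is \emph{universal} if it is adjacent to all other vertices. A \emph{clique cutset} is a clique, possibly empty, whose removal leaves a disconnected graph.

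\begin{proposition}[\cite{Tarjan}]\label{prop:cutset}
In polynomial time one can find a clique cutset of a graph or conclude that it has none.
\end{proposition}

\head{Chordal and Distance Hereditary Graphs.}
A \emph{hole} is an induced cycle of length at least four, and it is \emph{long} if its length is at least five. A graph is \emph{chordal} if it has no hole. The \emph{house} is a $5$-cycle with one chord, the \emph{domino} is a $6$-cycle with one chord joining opposite vertices, and the \emph{gem} is a path on four vertices together with a universal vertex. Distinct vertices $u,u'$ are \emph{twins} if $N(u)\setminus\{u'\}=N(u')\setminus\{u\}$.

\begin{proposition}[\cite{FG}]\label{prop:peo}
The vertices of a chordal graph can be ordered so that the later neighbors of each vertex form a clique.
\end{proposition}

\begin{proposition}[\cite{BM}]\label{prop:dh}
A graph is distance hereditary if and only if it has no long hole and no induced house, domino or gem. A non-empty distance hereditary graph has a vertex of degree at most one or a pair of twins.
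\end{proposition}

From now on $\F$ is one of these two classes. Both can be recognized in polynomial time~\cite{FG,BM}. The \emph{obstructions} are the holes in the chordal case, and the induced subgraphs listed in Proposition~\ref{prop:dh} in the distance hereditary case. A \emph{solution} of $G$ is a set $S$ with $G-S\in\F$, and $\opt$ is the least weight of a solution of the input graph. If $S$ is an inclusion-minimal solution, then every $s\in S$ has a \emph{private} obstruction, namely one that meets $S$ exactly in $s$.

\head{Local Ratio.}
We use the following standard form of the local ratio method~\cite{BE,BBF}.

\begin{lemma}\label{lem:lr}
Let $G$ be a graph. Suppose that in every induced subgraph $G'\notin\F$ of $G$ we can find, in polynomial time, an obstruction $C$ such that $|S\cap C|\le r$ for every minimal solution $S$ of $G'$. Then for any non-negative weights we can find an $r$-approximate solution of $G$ in polynomial time.
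\end{lemma}

\begin{proof}
If $G\in\F$, return $\emptyset$. Otherwise find $C$, and let $v$ be a vertex of $C$ of least weight $\delta$. Obtain $w'$ from $w$ by subtracting $\delta$ on $C$. Recursively compute an $r$-approximate solution $S'$ of $(G-v,w')$, and return a minimal solution $S\subseteq S'\cup\{v\}$ of $G$. Let $S^*$ be any solution of $G$. Since $w'(v)=0$, we have $w'(S)\le w'(S')\le r\,w'(S^*)$. Moreover, $\delta|S\cap C|\le r\delta|S^*\cap C|$. The sum of these inequalities is $w(S)\le r\,w(S^*)$.
\end{proof}

\section{The Ordering Relaxation}\label{sec:lp}

In this section we set up the linear program used by both algorithms. Let $(\ell,k)=(3,6)$ for chordal graphs and $(\ell,k)=(4,13)$ for distance hereditary graphs.

Let $\prec$ be a linear ordering of a set $U\subseteq V(G)$. A vertex $v\in U$ is \emph{unsound} if $G[U]$ has an induced path on $\ell$ vertices of which $v$ is both an internal vertex and the earliest vertex. Otherwise $v$ is \emph{sound}. For $\ell=3$, a vertex is sound exactly when its later neighbors in $U$ form a clique. For $\ell=4$, orderings without unsound vertices are the semi-perfect elimination orderings of Jamison and Olariu~\cite{JO}.

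\begin{observation}\label{obs:order}
Every graph in $\F$ has an ordering in which all vertices are sound.
\end{observation}

\begin{proof}
For chordal graphs this is Proposition~\ref{prop:peo}. In a non-empty distance hereditary graph $H$ it suffices to find a vertex that is internal to no induced path on four vertices, since we can place it first and repeat. A vertex of degree at most one will do. If there is none, let $u,u'$ be twins, and by induction let $v$ be a suitable vertex of $H-u'$. An induced path on four vertices that contains $u'$ does not contain $u$, and it stays an induced path when $u'$ is replaced by $u$. So $v$ is suitable in $H$ too.
\end{proof}

\head{The Linear Program.}
There is a variable $z(v)\ge0$ for each vertex, a variable $x(u,v)$ for each ordered pair of distinct vertices, and a variable $y(U,\prec)\ge0$ for each set $U$ of at most $k$ vertices and each ordering $\prec$ of $U$. We minimize $\sum_v w(v)z(v)$ subject to
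\begin{align*}
\textstyle\sum_{\prec}y(U,\prec)&=1 &&\text{for all }U,\\
\textstyle\sum_{\prec\,:\,u\prec v}y(U,\prec)&=x(u,v) &&\text{for all }U\text{ and all distinct }u,v\in U,\\
\textstyle\sum_{\prec\,:\,v\text{ is unsound}}y(U,\prec)&\le z(v) &&\text{for all }U\text{ and all }v\in U,\\
z(O)&\ge1 &&\text{for all obstructions }O\text{ on at most }k\text{ vertices}.
\end{align*}
The program has polynomial size. We fix an optimal solution and denote its value by $\fopt$. Note that $x(u,v)+x(v,u)=1$.

\begin{observation}\label{obs:relax}
$\fopt\le\opt$.
\end{observation}

\begin{proof}
Given a solution $S$, order $V(G)$ by listing $S$ first and then $G-S$ as in Observation~\ref{obs:order}. A path whose earliest vertex lies outside $S$ avoids $S$. Hence the vertices outside $S$ are sound in every restriction of this ordering. Let $z$ be the indicator of $S$, and let $x$ and $y$ describe the ordering and its restrictions.
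\end{proof}

A pair $(u,v)$ is \emph{forward} in $\prec$ if $u\prec v$. Pairs $e_1,\dots,e_r$ \emph{exclude each other via} a vertex set $Z$ if there is a set $U$ of at most $k$ vertices, containing $Z$ and the vertices of the pairs, with the following property: in every ordering of $U$ in which all vertices of $Z$ are sound, at most one of the pairs is forward.

\begin{lemma}\label{lem:excl}
If $e_1,\dots,e_r$ exclude each other via $Z$, then $\sum_i x(e_i)\le1+(r-1)z(Z)$.
\end{lemma}

\begin{proof}
Draw an ordering of $U$ from the distribution $y(U,\cdot)$. The left-hand side is the expected number of forward pairs. This number is at most $r$, and it exceeds $1$ with probability at most $z(Z)$.
\end{proof}

\head{Tracks.}
A \emph{track} is a walk on at least $\ell-1$ vertices in which any $\ell$ or fewer consecutive vertices are distinct and induce a path. A \emph{segment} is a track on exactly $\ell-1$ vertices. If a segment runs from $u$ to $v$, then its \emph{value} is $x(u,v)$, and it is \emph{forward} if $(u,v)$ is. Reversing a segment of value $t$ gives a segment of value $1-t$. An \emph{$(\alpha,\beta)$-climb} is a track whose first segment has value at most $\alpha$ and whose last segment has value at least $\beta$.

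\begin{lemma}\label{lem:step}
Let $(v_1,\dots,v_\ell)$ be a track and let $Z$ be the set of its internal vertices. In an ordering in which the vertices of $Z$ are sound, if $v_2\prec v_\ell$ then $v_1\prec v_{\ell-1}$. Moreover,
\begin{equation}\label{eq:step}
x(v_2,v_\ell)\le x(v_1,v_{\ell-1})+z(Z).
\end{equation}
\end{lemma}

\begin{proof}
If $v_2\prec v_\ell$ and $v_{\ell-1}\prec v_1$, then the earliest vertex of the path is internal, and so it is unsound. Thus $(v_2,v_\ell)$ and $(v_{\ell-1},v_1)$ exclude each other via $Z$, and Lemma~\ref{lem:excl} gives~\eqref{eq:step}.
\end{proof}

\section{Weighted Chordal Vertex Deletion}\label{sec:chordal}

This section is devoted to Theorem~\ref{thm:chordal}. Here $\ell=3$, so a segment is an edge with a direction. The algorithm has two components. The first is purely combinatorial and handles a special class of graphs that we call tame. The second rounds the relaxation so as to make an arbitrary graph tame.

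\subsection{Tame Graphs}\label{sec:tame}

Let $C$ be a hole. With respect to $C$, a vertex $v$ is a \emph{hub} if $C\subseteq N[v]$, it is \emph{far} if $C\cap N[v]=\emptyset$, and it is \emph{mixed} otherwise. In particular, the vertices of $C$ are mixed. A segment $(u,v)$ is a \emph{step down} if $u$ is a hub and $v$ is mixed, or if $u$ is mixed and $v$ is far. The reverse of a step down is a \emph{step up}.

\begin{definition}
A graph is \emph{tame} if it has no hole of length at most six and, with respect to each hole, no track begins with a step down and ends with a step up.
\end{definition}

Induced subgraphs of tame graphs are tame. The aim of this subsection is the next lemma.

\begin{lemma}\label{lem:tame}
On tame graphs, \wcvd has a polynomial-time $4$-approximation algorithm.
\end{lemma}

We first look at tame graphs without clique cutsets.

\begin{lemma}\label{lem:atom}
Let $C$ be a hole in a tame graph $G$ that has no clique cutset. Then every vertex of $G$ is universal or is mixed with respect to $C$.
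\end{lemma}

\begin{proof}
Let $K$ be the set of hubs. It is a clique, because two non-adjacent hubs and two non-adjacent vertices of $C$ would form a hole of length four. Let $M$ be the set of mixed vertices that are adjacent to all of $K$. Then $C\subseteq M$, and it suffices to show that $V(G)=K\cup M$.

Suppose that $G-(K\cup M)$ has a component $Y$. If $N(Y)$ were a clique, then it would miss a vertex of $C$ and so be a clique cutset. Hence $N(Y)$ contains two non-adjacent vertices $p,q$, and these must lie in $M$. Let $R$ be an induced path from $p$ to $q$ whose internal vertices lie in $Y$. It contains no hub.

If $R$ contains a far vertex, take a maximal subpath of far vertices and extend it by one vertex of $R$ at each end. The result is a track that begins with a step down and ends with a step up, which is impossible. So all vertices of $R$ are mixed. An internal vertex of $R$ is not in $M$, and is therefore non-adjacent to some $a\in K$. Take a maximal subpath of $R$ consisting of non-neighbors of $a$. Since $p,q\in N(a)$, it is preceded on $R$ by some $r\in N(a)$ and followed by some $r'\in N(a)$. Then $(a,r,\dots,r',a)$ is a track that begins with a step down and ends with a step up, a contradiction.
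\end{proof}

When all vertices are mixed, any hole can be used to reroute any other.

\begin{lemma}\label{lem:reroute}
Let $G$ be a graph with no hole of length at most six, in which every vertex is mixed with respect to every hole. Let $C$ and $D$ be holes, let $s\in C\setminus D$, and let $W=C\cup(D\cap N(s))$. Then $G[W\setminus\{s\}]$ has a hole.
\end{lemma}

\begin{proof}
We start with two facts about an arbitrary hole $Q$.

\smallskip\noindent
\emph{(i) For every vertex $v$, the set $N[v]\cap Q$ induces a path.}
This is clear if $v\in Q$. Otherwise, as $v$ is mixed, it is enough to show that $Q-N[v]$ is connected. Suppose that it has two components $Q_1,Q_2$. Each $Q_i$ has two neighbors on $Q$. They are distinct and non-adjacent, since otherwise $Q$ would have no room for the other component. Together with $Q_i$ and $v$ they form a hole $Q_i'$. As $|Q_2'|\ge7$, the path $Q_2$ has an internal vertex. This vertex is far with respect to $Q_1'$, a contradiction.

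\smallskip\noindent
\emph{(ii) For every edge $uv$, the set $N[u]\cap N[v]\cap Q$ is non-empty.}
This is clear if $u$ or $v$ is on $Q$. Otherwise, suppose that the paths $N[u]\cap Q$ and $N[v]\cap Q$ are disjoint. No edge joins them, as it would form a hole of length four with $u$ and $v$. Let $P_1,P_2$ be the two subpaths of $Q$ that have one end in each of them and no internal vertex in either. Each $P_i$ forms a hole with $u$ and $v$, so $|P_i|\ge5$. The third vertex of $P_2$ is then far with respect to the hole $P_1\cup\{u,v\}$, a contradiction.

\smallskip
Now suppose that $G[W\setminus\{s\}]$ is chordal. Consider the pairs $(C',R)$ in which $C'\subseteq W$ is a hole through $s$, and $R$ is a path in $G[W\cap N(s)]$ between the two neighbors of $s$ on $C'$. There is such a pair with $C'=C$. Indeed, $D\cap N(s)$ is connected by (i), and by (ii) every neighbor of $s$ belongs to this set or has a neighbor in it. Choose a pair with $R$ as short as possible, and let $a,b$ be the ends of $R$. Then $R$ is induced, it has an internal vertex, and its internal vertices are not on $C'$.

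Let $r$ be the neighbor of $a$ on $R$, and let $f$ be the neighbor of $a$ on $C'-s$. The paths $R$ and $C'-s$ form a cycle in $G[W\setminus\{s\}]$, and $r,f$ are the only vertices of this cycle adjacent to $a$. Hence $r\sim f$, for otherwise $a$ and a shortest $r$--$f$ path through the other vertices of the cycle would form a hole.

By (i), $P=N[r]\cap C'$ is an induced path. It contains $s,a,f$, and it is not all of $C'$. Replacing the internal vertices of $P$ by $r$ therefore turns $C'$ into a hole $C''\subseteq W$. If $r\sim b$, then $s$ is internal to $P$, so $C''\subseteq W\setminus\{s\}$, contrary to our assumption. If $r\not\sim b$, then $s$ lies on $C''$ with neighbors $r$ and $b$, and the pair $(C'',R-a)$ contradicts the choice of $R$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tame}]
By Lemma~\ref{lem:lr}, it suffices to find, in a tame graph $G$ that is not chordal, a hole that meets every minimal solution in at most four vertices. A vertex $v$ lies on a hole if and only if two non-adjacent neighbors of $v$ are joined by a path with no internal vertex in $N[v]$. So we can find a hole through $v$, if there is one, in polynomial time. Vertices on no hole belong to no minimal solution, and we discard them.

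We maintain a non-empty set $A$ and a clique $K$ disjoint from it such that $N(A)\subseteq K$. Initially $A=V(G)$ and $K=\emptyset$. Suppose that $G[A\cup K]$ has a clique cutset $K'$ (Proposition~\ref{prop:cutset}). The clique $K$ meets at most one component of $G[A\cup K]-K'$, so some component $A'$ is contained in $A$. We replace $(A,K)$ by $(A',K')$. This preserves the invariant and shrinks $A\cup K$. Eventually $G[A\cup K]$ has no clique cutset, and we output any hole $C$ through a vertex of $A$.

A hole has no clique cutset, so every hole that meets $A$ lies in $A\cup K$. It even lies in the graph $G^*$ obtained from $G[A\cup K]$ by removing its universal vertices. By Lemma~\ref{lem:atom}, $G^*$ satisfies the hypothesis of Lemma~\ref{lem:reroute}.

Let $S$ be a minimal solution of $G$. Suppose that $s,t\in S\cap A$ are distinct and non-adjacent, and let $C_s,C_t$ be private holes for them. By Lemma~\ref{lem:reroute}, there is a hole inside $(C_s\cup(C_t\cap N(s)))\setminus\{s\}$. As $t\notin N(s)$, this hole avoids $S$, a contradiction. Thus $S\cap A$ is a clique. The hole $C$ has at most two vertices in each of the cliques $S\cap A$ and $K$, and therefore $|S\cap C|\le4$.
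\end{proof}

\subsection{General Graphs}\label{sec:chordalgen}

We now show how to reach the special case.

\begin{lemma}\label{lem:totame}
In polynomial time one can find a set $X\subseteq V(G)$ such that $G-X$ is tame and $w(X)\le50\cdot\fopt$.
\end{lemma}

\noindent{\bf Preprocessing.}
Let $\eps=1/50$ and $\mu=1/3+2\eps$. Let $S_0=\{v:z(v)\ge\eps\}$ and $G_1=G-S_0$. The graph $G_1$ has no hole of length at most six, and $z(v)<\eps$ for all its vertices. For the rest of the proof of Lemma~\ref{lem:totame}, tracks and neighborhoods are taken in $G_1$.

\head{Passages.}
A segment is \emph{heavy} if its value is at least $\mu$. Let $H(v)$ be the set of neighbors $a$ of $v$ for which $(v,a)$ is heavy.

\begin{observation}\label{obs:twocliques}
The set $H(v)$ can be partitioned in polynomial time into two possibly empty cliques $H_1(v)$ and $H_2(v)$.
\end{observation}

\begin{proof}
If $a,b,c\in N(v)$ are pairwise non-adjacent, then $(v,a),(v,b),(v,c)$ exclude each other via $\{v\}$. Their values then sum to less than $1+2\eps<3\mu$. So the complement of $G_1[H(v)]$ has no triangle. It has no longer induced odd cycle either, since the complement of an odd cycle of length at least five contains a hole of length four or five. Hence it is bipartite.
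\end{proof}

Fix such a partition for each $v$. A \emph{passage} through $v$ is a track $(a',a,v,b,b')$ in which the four segments $(v,a)$, $(a,a')$, $(v,b)$, $(b,b')$ are heavy. Its \emph{side} is the index $\sigma\in\{1,2\}$ with $a\in H_\sigma(v)$. Since $a\not\sim b$, the vertex $b$ lies in the other clique. The reverse of a passage is thus a passage of the other side. The key fact is that passages of the same side can be spliced.

\begin{lemma}\label{lem:splice}
Let $(a',a,v,b,b')$ and $(c',c,v,d,d')$ be passages of the same side. Then $(a',a,v,d,d')$ or $(a',a,d,d')$ is a track.
\end{lemma}

\begin{proof}
One of the two cliques contains $a$ and $c$, and the other contains $b$ and $d$. If $a\not\sim d$, then the first sequence is a track. So assume that $a\sim d$. Since $c\not\sim d$ and $a\not\sim b$, we get $c\ne a$ and $b\ne d$, and thus $c\sim a$ and $b\sim d$. It follows that $b\not\sim c$, as otherwise $a,c,b,d$ would form a hole of length four.

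We claim that $a\not\sim d'$. Suppose that $a\sim d'$, and consider an ordering of $\{v,a,b,c,d,d'\}$ in which $v$, $a$ and $d$ are sound. As $b\not\sim c$, at most one of $(v,b)$ and $(v,c)$ is forward. If $d\prec d'$, then we deduce in turn that
\begin{itemize}
\setlength{\itemsep}{0pt}
\item $v\prec d$, because $d$ is sound and $v\not\sim d'$;
\item $v\prec a$, because otherwise $a$ would precede its non-adjacent neighbors $v$ and $d'$;
\item $c\prec v$ and $b\prec v$, because $v$ is sound, $c\not\sim d$ and $b\not\sim a$.
\end{itemize}
Hence the heavy segments $(v,b),(v,c),(d,d')$ exclude each other via $\{v,a,d\}$. By Lemma~\ref{lem:excl} their values sum to less than $1+6\eps=3\mu$. This contradiction proves the claim.

The same argument, applied to the passages $(d',d,v,c,c')$ and $(b',b,v,a,a')$, gives $d\not\sim a'$. Finally, $a\ne d'$ and $d\ne a'$, since $a',d'\notin N(v)$. So $(a',a,d,d')$ is a track.
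\end{proof}

\head{Cutting Climbs.}
If there is a passage of side $\sigma$ through $v$, let
\[
\pi(v,\sigma)=\min\{\,x(a',a)+z(a)\;:\;(a',a,v,b,b')\text{ is a passage of side }\sigma\,\}.
\]
For a real number $\theta$, let
\[
X_\theta=\{\,v\in V(G_1)\;:\;\pi(v,\sigma)\le\theta<\pi(v,\sigma)+z(v)\text{ for some }\sigma\,\}.
\]

\begin{lemma}\label{lem:cut}
If $\mu+\eps\le\theta\le1-\mu$, then $X_\theta$ intersects every $(\theta-\eps,\theta+\eps)$-climb.
\end{lemma}

\begin{proof}
Suppose not, and let $(v_0,\dots,v_m)$ be a shortest such climb that avoids $X_\theta$. All its segments except the first have value greater than $\theta-\eps\ge\mu$, so they are heavy. By~\eqref{eq:step}, the value grows by less than $\eps$ from one segment to the next, so $m\ge4$. We prove the following for $i=2,\dots,m-1$:
\begin{equation}\label{eq:inv}
\text{there is a track }(a',a,v_i,v_{i+1})\text{ with }x(a',a)+z(a)\le\theta.
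\end{equation}
The vertices $a',a$ need not lie on the climb and need not avoid $X_\theta$. For $i=2$ take $(a',a)=(v_0,v_1)$.

Assume~\eqref{eq:inv} for some $i\le m-2$. By~\eqref{eq:step}, both $x(a',a)$ and $x(a,v_i)$ are at most $\theta\le1-\mu$. So $(a,a')$ and $(v_i,a)$ are heavy, and $(a',a,v_i,v_{i+1},v_{i+2})$ is a passage. Let $\sigma$ be its side. Then $\pi(v_i,\sigma)\le\theta$, and since $v_i\notin X_\theta$ we even have $\pi(v_i,\sigma)+z(v_i)\le\theta$. Let $p',p$ be the first two vertices of a passage that attains $\pi(v_i,\sigma)$. Lemma~\ref{lem:splice} leaves two cases. If $(p',p,v_{i+1},v_{i+2})$ is a track, then it satisfies~\eqref{eq:inv} for $i+1$. If $(p',p,v_i,v_{i+1},v_{i+2})$ is a track, then its last four vertices do, because~\eqref{eq:step} gives
\[
x(p,v_i)+z(v_i)\le x(p',p)+z(p)+z(v_i)=\pi(v_i,\sigma)+z(v_i)\le\theta .
\]

This proves~\eqref{eq:inv}. For $i=m-1$, two applications of~\eqref{eq:step} yield $x(v_{m-1},v_m)\le\theta+z(v_{m-1})<\theta+\eps$, a contradiction.
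\end{proof}

\head{The Algorithm.}
For $\theta\in[29\eps,31\eps]$, put $\theta'=54\eps-\theta\in[23\eps,25\eps]$. Since $\mu+\eps<20\eps$ and $1-\mu>31\eps$, Lemma~\ref{lem:cut} applies to both $\theta$ and $\theta'$. We choose $\theta$ to minimize $w(X_\theta)+w(X_{\theta'})$ and output
\[
X=S_0\cup X_\theta\cup X_{\theta'}.
\]
The numbers $\pi(v,\sigma)$ are found by enumerating all passages. The function to be minimized is piecewise constant with $\OO(n)$ known breakpoints. So the running time is polynomial.

\head{Approximation Factor.}
For each $v\in V(G_1)$, the set of reals $t$ with $v\in X_t$ has measure at most $2z(v)$. The ranges of $\theta$ and $\theta'$ are disjoint intervals of length $2\eps$. Hence the average of $w(X_\theta)+w(X_{\theta'})$ over $\theta$ is at most $\frac1\eps\sum_{v\in V(G_1)}w(v)z(v)$. Also $w(S_0)\le\frac1\eps\sum_{v\in S_0}w(v)z(v)$. Altogether, $w(X)\le50\cdot\fopt$.

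\head{Tameness.}
It remains to show that $G-X$ is tame. The reason is that every step down has a small value.

\begin{lemma}\label{lem:down}
Let $C$ be a hole of $G-X$, and let $e$ be a step down with respect to $C$ in $G-X$. Then $x(e)<1-\theta+3\eps$.
\end{lemma}

\begin{proof}
Let $p$ be the mixed end of $e$. Thus $e=(p,u)$ with $u$ far, or $e=(a,p)$ with $a$ a hub. Let $Q$ be a component of $C-N[p]$. It is a path, and by extending it along $C$ at both ends we obtain a track
\[
T=(c_1,q_1,\dots,q_2,c_2),
\]
where $q_1,q_2$ are the ends of $Q$ and $c_1,c_2\in N[p]$. Possibly $c_1=c_2$. Since $c_i\sim q_i$, we have $c_i\ne p$, and so $(p,c_i,q_i)$ is an induced path. Put $e_i=(c_i,q_i)$. The pairs $e,e_1,e_2$ involve at most six vertices, and we consider orderings of these. If $c_i$ is sound and $e_i$ is forward, then $p\prec c_i\prec q_i$.

\smallskip\noindent
\emph{The pairs $e_1,e_2$ exclude each other via $\{p,c_1,c_2\}$.}
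Suppose that these vertices are sound and both pairs are forward. If $c_1=c_2$, then this vertex precedes both its neighbors on $C$. If $c_1\sim c_2$, then $q_1,c_1,c_2,q_2$ are consecutive on $C$, and the earlier of $c_1,c_2$ precedes both its neighbors on $C$. In the remaining case, $p$ precedes its non-adjacent neighbors $c_1,c_2$. Each case contradicts soundness.

\smallskip\noindent
\emph{The pairs $e,e_i$ exclude each other via the set consisting of $c_i$ and the first vertex of $e$.}
Suppose that $c_i$ is sound and both pairs are forward. If $e=(p,u)$, then $p$ precedes its non-adjacent neighbors $u$ and $c_i$. If $e=(a,p)$, then $a\prec p\prec c_i\prec q_i$, so $a$ precedes its non-adjacent neighbors $p$ and $q_i$. In both cases the first vertex of $e$ is unsound.

\smallskip
Consequently $e,e_1,e_2$ exclude each other via a set of at most four vertices. Lemma~\ref{lem:excl} gives
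\begin{equation}\label{eq:three}
x(e)+x(e_i)<1+2\eps\quad(i=1,2),\qquad x(e)+x(e_1)+x(e_2)<1+8\eps .
\end{equation}
Assume that $x(e)\ge1-\theta+3\eps$. Then $x(e_1),x(e_2)<\theta-\eps$. The track $T$ begins with $e_1$, ends with the reverse of $e_2$, and avoids $X_\theta$. By Lemma~\ref{lem:cut}, $1-x(e_2)<\theta+\eps$. The reverse of $T$ likewise gives $1-x(e_1)<\theta+\eps$. Since $1=50\eps$ and $\theta\le31\eps$, we obtain
\[
x(e)+x(e_1)+x(e_2)>3-3\theta+\eps\ge58\eps=1+8\eps,
\]
which contradicts~\eqref{eq:three}.
\end{proof}

Fix a hole of $G-X$. By Lemma~\ref{lem:down}, a step down has value less than $1-\theta+3\eps=\theta'-\eps$. A step up has value greater than $\theta-3\eps\ge26\eps\ge\theta'+\eps$. A track in $G-X$ that begins with a step down and ends with a step up would therefore be a $(\theta'-\eps,\theta'+\eps)$-climb avoiding $X_{\theta'}$. Lemma~\ref{lem:cut} rules this out. So $G-X$ is tame, and Lemma~\ref{lem:totame} is proved.

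\begin{proof}[Proof of Theorem~\ref{thm:chordal}]
Compute $X$ by Lemma~\ref{lem:totame}, and then a solution $S$ of $G-X$ by Lemma~\ref{lem:tame}. The optimum of $G-X$ is at most that of $G$. Hence $X\cup S$ is a solution of $G$ of weight at most $50\cdot\fopt+4\cdot\opt\le54\cdot\opt$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pto}]
Add the constraint $z(O)\ge1$ for every induced gem $O$, and run the same algorithm. Now $S_0$ intersects all gems, so the remaining graph is ptolemaic. The value of the new program and the optimum of \wcvd on $G-X$ are both at most the optimum for ptolemaic deletion on $G$. The ratio is thus again $50+4$.
\end{proof}

\section{Weighted Distance Hereditary Vertex Deletion}\label{sec:dh}

We turn to Theorem~\ref{thm:dh}. Here $\ell=4$ and $k=13$, so a segment is an induced path on three vertices with a direction. As before, we first solve a special case, this time exactly, and then reduce to it by rounding.

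\paragraph{Preliminaries.}
Call a graph \emph{clean} if it has no obstruction on at most $13$ vertices. Any $13$ or fewer vertices of a clean graph induce a distance hereditary graph. Part (c) below is a local form of a property of distance levels due to Bandelt and Mulder~\cite{BM}.

\begin{lemma}\label{lem:clean}
The following hold in a clean graph.
\begin{enumerate}
\setlength{\itemsep}{0pt}
\item[(a)] A track on at most $13$ vertices is an induced path.
\item[(b)] If an induced path and a walk have the same ends and together use at most $13$ vertices, then the walk is at least as long as the path.
\item[(c)] Let $W$ be a connected set of at most six vertices that is disjoint from $N[v]$. If each of $u,u'\in W$ has a neighbor in $N(v)$, then $N(v)\cap N(u)=N(v)\cap N(u')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Otherwise, choose vertices $v_i,v_j$ of the track that are equal or adjacent, with $j-i\ge2$ as small as possible. The definition of a track gives $j-i\ge4$. If $v_i=v_j$, then $v_i\sim v_{j-1}$, contrary to the choice. So $v_i,\dots,v_j$ form a long hole on at most $13$ vertices, a contradiction.

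(b) The vertices involved induce a distance hereditary graph, in which the path is a shortest path.

(c) Suppose that $t\in N(v)\cap N(u)$ is not adjacent to $u'$. A shortest $v$--$u'$ path inside $W\cup\{v,t\}$ is induced and has length at least three. There is also a $v$--$u'$ walk of length two, which contradicts (b). The other inclusion is symmetric.
\end{proof}

\subsection{Coherent Graphs}\label{sec:coherent}

A \emph{closed track} is a cyclic sequence $C=(c_i)_{i\in\mathbb{Z}_m}$ with $m\ge14$ in which every four consecutive vertices form a track. Every long hole of a clean graph is a closed track. The \emph{layers} of $C$ are the sets $L_i=N(c_{i-1})\cap N(c_{i+1})$.

\begin{lemma}\label{lem:layers}
Let $C$ be a closed track in a clean graph and let $u\in L_i$. Replacing $c_i$ by $u$ gives a closed track with the same layers. Consequently, a vertex set that meets all layers of $C$ does not induce a distance hereditary graph.
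\end{lemma}

\begin{proof}
By Lemma~\ref{lem:clean}(a), $(c_{i-3},\dots,c_{i+3})$ is an induced path. It is therefore a shortest path in the distance hereditary graph induced by its vertices and $u$. Replacing $c_i$ by $u$ gives a walk of the same length, which must again be an induced path. So the new sequence is a closed track.

Only the layers $L_{i-1}$ and $L_{i+1}$ can change. Lemma~\ref{lem:clean}(c), with $v=c_{i+2}$ and $W=\{c_i,c_{i-1},u\}$, gives $N(c_{i+2})\cap N(u)=N(c_{i+2})\cap N(c_i)$. Hence $L_{i+1}$ is unchanged, and by symmetry so is $L_{i-1}$.

If a set meets all layers, then replacing the $c_i$ one after another yields a closed track inside that set. In any ordering of the set, the earliest vertex of this closed track is unsound. The last claim now follows from Observation~\ref{obs:order}.
\end{proof}

\begin{definition}
A graph is \emph{coherent} if it is clean and, whenever two long holes $C$ and $D$ share a vertex, $D$ meets all layers of $C$.
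\end{definition}

\begin{lemma}\label{lem:coherent}
On coherent graphs, \wdh can be solved optimally in polynomial time.
\end{lemma}

\begin{proof}
Induced subgraphs of a coherent graph are coherent, and all their obstructions are long holes. An obstruction can be found by deleting vertices for as long as the graph stays outside $\F$. By Lemma~\ref{lem:lr} with $r=1$, it suffices to show that a minimal solution $S$ has at most one vertex on any long hole $C$.

Suppose that $c_i,c_j\in S$ with $i\ne j$, and let $D_i,D_j$ be private long holes for these vertices. Both meet all layers of $C$. Since $C$ is a long hole, the only layer containing $c_i$ is $L_i$, and the only layer containing $c_j$ is $L_j$. Hence $D_i\setminus S$ meets every layer other than $L_i$, and $D_j\setminus S$ meets $L_i$. By Lemma~\ref{lem:layers}, $S$ is not a solution, a contradiction.
\end{proof}

\subsection{General Graphs}\label{sec:dhgen}

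\begin{lemma}\label{lem:tocoherent}
In polynomial time one can find a set $X\subseteq V(G)$ such that $G-X$ is coherent and $w(X)\le124\cdot\fopt$.
\end{lemma}

\noindent{\bf Preprocessing.}
We now let $\eps=1/124$ and $\mu=48\eps$, so that $3\mu=1+20\eps$. Let $S_0=\{v:z(v)\ge\eps\}$ and $G_1=G-S_0$. The graph $G_1$ is clean, and $z(v)<\eps$ for all its vertices. Tracks, neighborhoods and layers are taken in $G_1$ unless stated otherwise.

\head{Arms and Passages.}
An \emph{arm} at $v$ is a track $A=(v,a_1,a_2,a_3,a_4)$. By Lemma~\ref{lem:clean}(a) it is an induced path. Its \emph{type} is the set $\tau(A)=N(v)\cap N(a_2)$, and its \emph{tip} is the segment $(a_2,a_3,a_4)$. The arm is \emph{heavy} if its tip has value at least $\mu$. The vertices of arms called $B$, $A'$ and $B'$ are denoted by $b_j$, $a_j'$ and $b_j'$, respectively.

\begin{lemma}\label{lem:arms}
Let $v\in V(G_1)$.
\begin{enumerate}
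\setlength{\itemsep}{0pt}
\item[(a)] If $A$ and $B$ are arms at $v$ of different types, then $A\cup B$ contains an induced path that begins with the reversed tip of $A$ and ends with the tip of $B$.
\item[(b)] Among any three arms at $v$ of pairwise different types, at least one is not heavy.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Both tips avoid $N[v]$. By Lemma~\ref{lem:clean}(c) their union is not connected, so they are disjoint and no edge joins them. By Lemma~\ref{lem:clean}(b), $b_1$ is adjacent to neither $a_3$ nor $a_4$. Thus, inside $A\cup B$, the only neighbor of $a_4$ is $a_3$, and the only neighbors of $a_3$ are $a_2$ and $a_4$. The same holds for $b_4$ and $b_3$. Any shortest $a_4$--$b_4$ path inside $A\cup B$ is therefore as required.

(b) The three arms have at most $13$ vertices. Let $Z$ consist of $v$ and the internal vertices of the arms, so that $|Z|\le10$. Consider an ordering of the vertices of the arms in which all of $Z$ is sound, and let $A,B$ be two of the arms. If the tip of $B$ is forward, then Lemma~\ref{lem:step}, applied repeatedly along the path from (a), shows that the reversed tip of $A$ is forward. So the tip of $A$ is not. Hence the three tips exclude each other via $Z$, and their values sum to less than $1+20\eps=3\mu$.
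\end{proof}

Two arms $A,B$ at $v$ are \emph{opposite} if $(a_4,\dots,a_1,v,b_1,\dots,b_4)$ is a track. Then $a_1\in\tau(A)\setminus\tau(B)$ and $b_1\in\tau(B)\setminus\tau(A)$, so their types differ. In this section, a \emph{passage} through $v$ is an ordered pair $(A,B)$ of opposite heavy arms at $v$, and its \emph{side} is $\tau(A)$. By Lemma~\ref{lem:arms}(b), the passages through $v$ have at most two different sides.

\begin{lemma}\label{lem:splice2}
If $(A,B')$ and $(A',B)$ are passages through $v$ of the same side, then $(A,B)$ is a passage.
\end{lemma}

\begin{proof}
We have $\tau(A)=\tau(A')$. Heavy arms at $v$ have at most two types, so $\tau(B)=\tau(B')$ as well. From $a_1\notin\tau(B')=\tau(B)$ we get $a_1\not\sim b_2$ and $a_1\ne b_1$. From $b_1\notin\tau(A')=\tau(A)$ we get $b_1\not\sim a_2$. Also $a_1\in\tau(A')$, that is, $a_1\sim a_2'$. If $a_1\sim b_1$, then the walk $(a_2',a_1,b_1,b_2)$ would be shorter than the induced path $(a_2',a_1',v,b_1,b_2)$, contrary to Lemma~\ref{lem:clean}(b). So $a_1\not\sim b_1$. Therefore $(a_2,a_1,v,b_1)$ and $(a_1,v,b_1,b_2)$ are induced paths, which means that $A$ and $B$ are opposite.
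\end{proof}

\head{Cutting Climbs.}
For an arm $A$, let
\[
\varphi(A)=x(a_4,a_2)+z(a_3)+2z(a_2)+2z(a_1).
\]
If $\sigma$ is the side of a passage through $v$, let $\pi(v,\sigma)$ be the minimum of $\varphi(A)$ over all passages $(A,B)$ through $v$ of side $\sigma$. Let
\[
X_\theta=\{\,v\in V(G_1)\;:\;\pi(v,\sigma)\le\theta<\pi(v,\sigma)+2z(v)\text{ for some }\sigma\,\}.
\]

\begin{lemma}\label{lem:cut2}
If $\mu+5\eps\le\theta\le1-\mu$, then $X_\theta$ intersects every $(\theta-5\eps,\theta+5\eps)$-climb.
\end{lemma}

\begin{proof}
Suppose not, and let $(v_0,\dots,v_m)$ be a shortest such climb that avoids $X_\theta$. All its segments except the first have value greater than $\theta-5\eps\ge\mu$. By~\eqref{eq:step}, the value grows by less than $2\eps$ from one segment to the next, so $m\ge8$. We prove the following for $i=4,\dots,m-3$:
\begin{equation}\label{eq:inv2}
\text{some arm $A$ at $v_i$ has $\varphi(A)\le\theta$ and makes $(a_4,\dots,a_1,v_i,\dots,v_{i+3})$ a track.}
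\end{equation}
For $i=4$ take $A=(v_4,v_3,v_2,v_1,v_0)$.

Assume~\eqref{eq:inv2} for some $i\le m-4$, and let $B=(v_i,\dots,v_{i+4})$. The arm $B$ is heavy, and so is $A$, because $x(a_2,a_4)\ge1-\theta\ge\mu$. Thus $(A,B)$ is a passage. Let $(A',B')$ be a passage that attains $\pi(v_i,\tau(A))$. Since $\varphi(A')\le\theta$ and $v_i\notin X_\theta$, we have $\varphi(A')+2z(v_i)\le\theta$. By Lemma~\ref{lem:splice2}, $(a_4',\dots,a_1',v_i,\dots,v_{i+4})$ is a track. The arm $A''=(v_{i+1},v_i,a_1',a_2',a_3')$ then satisfies~\eqref{eq:inv2} for $i+1$, because~\eqref{eq:step} gives
\[
\varphi(A'')=x(a_3',a_1')+z(a_2')+2z(a_1')+2z(v_i)\le\varphi(A')+2z(v_i)\le\theta .
\]

This proves~\eqref{eq:inv2}. For $i=m-3$, five applications of~\eqref{eq:step} yield
\[
x(v_{m-2},v_m)\le\varphi(A)+2z(v_{m-3})+2z(v_{m-2})+z(v_{m-1})<\theta+5\eps,
\]
a contradiction.
\end{proof}

\head{The Algorithm.}
We choose $\theta\in[67\eps,71\eps]$ to minimize $w(X_\theta)$ and output $X=S_0\cup X_\theta$. As in Section~\ref{sec:chordalgen}, this takes polynomial time. The range of $\theta$ ensures that
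\begin{equation}\label{eq:range}
\theta-5\eps\ge\tfrac12\qquad\text{and}\qquad\theta+5\eps\le1-\mu .
\end{equation}
In particular, Lemma~\ref{lem:cut2} applies.

\head{Approximation Factor.}
For each $v\in V(G_1)$, the set of reals $t$ with $v\in X_t$ has measure at most $4z(v)$. The range of $\theta$ has length $4\eps$. Hence $w(X_\theta)\le\frac1\eps\sum_{v\in V(G_1)}w(v)z(v)$, and adding the weight of $S_0$ gives $w(X)\le124\cdot\fopt$.

\head{Coherence.}
Call a segment of $G-X$ \emph{strong} if it is the first segment of a track in $G-X$ whose last segment has value at least $\theta+5\eps$. This track may consist of a single segment. Strong segments have two properties.
\begin{itemize}
\item A segment and its reverse are never both strong. Indeed, by Lemma~\ref{lem:cut2} and~\eqref{eq:range}, a strong segment has value greater than $1/2$.
\item If the last segment of a track in $G-X$ is strong, then all its segments are strong, since two tracks can be concatenated along a common segment. In particular, along one direction of a closed track in $G-X$, either all segments are strong or none is.
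\end{itemize}
An arm in $G-X$ is \emph{outward} if its tip is strong, and \emph{inward} if its reversed tip is strong. No arm is both.

\begin{observation}\label{obs:inout}
The following hold for arms in $G-X$ at a common vertex.
\begin{enumerate}
\setlength{\itemsep}{0pt}
\item[(a)] Let two arms follow a closed track of $G-X$ in its two directions. If one is inward, then the other is outward.
\item[(b)] If an arm is outward, then every arm of a different type is inward.
\item[(c)] Among three arms of pairwise different types, at least one is inward.
\end{enumerate}
\end{observation}

\begin{proof}
Part (a) follows from the second property above, and so does (b) in view of Lemma~\ref{lem:arms}(a). For (c), Lemma~\ref{lem:arms}(b) provides an arm whose reversed tip has value greater than $1-\mu\ge\theta+5\eps$.
\end{proof}

\begin{lemma}
The graph $G-X$ is coherent.
\end{lemma}

\begin{proof}
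The graph is clean. Let $C$ and $D$ be long holes of $G-X$ that share a vertex. Index $C=(c_i)$ so that the segments running in the direction of decreasing indices are not strong. Since $c_i\in L_i$ for all $i$, the hole $D$ meets some layer of $C$. So it suffices to show that if $D$ contains a vertex $u\in L_i$, then $D$ meets $L_{i+1}$.

By Lemma~\ref{lem:layers}, replacing $c_i$ by $u$ gives a closed track in $G-X$. Its two arms at $u$ are $A=(u,c_{i-1},\dots,c_{i-4})$ and $B=(u,c_{i+1},\dots,c_{i+4})$, and the same lemma shows that $\tau(B)=L_{i+1}$. By the choice of the indexing, $B$ is not inward. Let $A',B'$ be the two arms at $u$ that follow $D$. If one of them has type $L_{i+1}$, then the neighbor of $u$ on that arm lies in $D\cap L_{i+1}$, and we are done.

Suppose then that $\tau(A')$ and $\tau(B')$ both differ from $\tau(B)$. They also differ from each other, so we may assume that $\tau(A')\ne\tau(A)$. The arms $A,B,A'$ now have pairwise different types. We use Observation~\ref{obs:inout}. By (c), $A$ or $A'$ is inward. If $A$ is inward, then $B$ is outward by (a), and so $A'$ is inward by (b). Thus $A'$ is inward in either case. Then $B'$ is outward by (a), and $B$ is inward by (b), a contradiction.
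\end{proof}

This completes the proof of Lemma~\ref{lem:tocoherent}.

\begin{proof}[Proof of Theorem~\ref{thm:dh}]
Compute $X$ by Lemma~\ref{lem:tocoherent}, and add an optimal solution of $G-X$ obtained from Lemma~\ref{lem:coherent}. The total weight is at most $124\cdot\fopt+\opt\le125\cdot\opt$.
\end{proof}

\section{Conclusion}

We obtained constant-factor approximation algorithms for \wcvd and \wdh from one relaxation, based on fractional elimination orderings. In both cases the rounding rests on the fact that a vertex has at most two heavy directions. Some questions remain.
\begin{itemize}
\setlength{\itemsep}{0pt}
\item What are the best ratios? In particular, can \wcvd be approximated within a factor of $2$, like \textsc{Weighted Feedback Vertex Set}?
\item Can a constant ratio be reached by a fast combinatorial algorithm?
\item Does the method extend to graphs with no long hole and no induced house or domino? This class contains both classes studied here.
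\item Our results do not cover deletion to rankwidth at most $\eta$ for $\eta\ge2$, for which~\cite{ALMSZ} asks for a polylogarithmic ratio. Is a constant ratio possible there as well?
\end{itemize}

\end{document}
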